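\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Subgroup Separable Hyperbolic Special Groups are Low Dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group is subgroup separable if its finitely generated subgroups are closed in the profinite topology, and subgroup conjugacy separable if finite quotients tell their conjugacy classes apart. We prove that a hyperbolic virtually special group with either property has virtual cohomological dimension at most $3$, and that its $\ell^2$-Betti numbers vanish above degree $1$. In dimension $2$ we show that subgroup separability is equivalent to local quasiconvexity and, for torsion-free groups, to subgroup conjugacy separability. No hyperbolic group $F_n\rtimes\Z$ has either property.
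\end{abstract}

\section{Introduction}

A classical theorem of M.~Hall says that free groups are \emph{subgroup separable} (LERF): their finitely generated subgroups are closed in the profinite topology. O.~Bogopolski and F.~Grunewald \cite{BG} proposed a companion property. A group is \emph{subgroup conjugacy separable} if two finitely generated subgroups are conjugate as soon as their images in each finite quotient are. Limit groups have both properties, by Wilton \cite{Wil} and by Chagas and Zalesskii \cite{CZ1}. So do closed hyperbolic $3$-manifold groups \cite{Ag,CZ2}.

Here \emph{special} means the fundamental group of a compact special cube complex. By Agol \cite{Ag}, every hyperbolic group acting geometrically on a CAT(0) cube complex is virtually special. The quasiconvex subgroups of such a group are closed \cite{HW}, and their conjugacy classes are studied in \cite{CZ1,BB}. This gives separability theorems for groups that are \emph{locally quasiconvex}, meaning that all finitely generated subgroups are quasiconvex. The one-relator groups of \cite{CZ1} are treated in this way.

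It is natural to ask for which hyperbolic virtually special groups ``quasiconvex'' can be replaced by ``finitely generated''. The negative results known to us concern particular families. They include the Rips construction \cite{HW} and free-by-cyclic groups with an asymmetric Bieri--Neumann--Strebel invariant \cite{LNW,Ku}. The closest to ours are those of Sun \cite{S1,S2}, who used amalgams of $3$-manifold groups to show that almost all arithmetic hyperbolic manifolds of dimension at least $4$ have non-separable subgroups. Our main result is an obstruction valid in the whole class.

\begin{thm}\label{main}
Let $G$ be a hyperbolic virtually special group which is subgroup separable or subgroup conjugacy separable. Then $G$ has virtual cohomological dimension at most $3$, and $\bt_k(G)=0$ for all $k\ge2$.
\end{thm}

Closed hyperbolic $3$-manifolds show that the bound is sharp. We do not classify the separable groups of dimension $3$. In dimension $2$ we obtain a complete answer: the sufficient condition used in \cite{CZ1} is also necessary.

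\begin{thm}\label{two}
Let $G$ be a hyperbolic virtually special group of rational cohomological dimension at most $2$. Then $G$ is subgroup separable if and only if it is locally quasiconvex. If $G$ is torsion-free, both conditions are equivalent to subgroup conjugacy separability.
\end{thm}

This applies, for instance, to all finitely presented $C'(1/6)$ groups \cite{Wi,Ag}. Theorem \ref{main} has the following consequence.

\begin{cor}\label{examples}
The following groups are neither subgroup separable nor subgroup conjugacy separable:
\begin{enumerate}
\item[(i)] fundamental groups of closed negatively curved manifolds of dimension at least $4$ which act geometrically on a CAT(0) cube complex;
\item[(ii)] hyperbolic Coxeter groups of virtual cohomological dimension at least $4$;
\item[(iii)] infinite finitely presented $C'(1/6)$ groups of positive Euler characteristic;
\item[(iv)] with overwhelming probability, random groups at density $0<d<1/6$.
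\end{enumerate}
\end{cor}

The proofs rest on a structure theorem which needs neither hyperbolicity nor separability. A \emph{component} of a group $A$ is a subgroup $K\ne1$ which is maximal subject to $\bt_1(K)=0$. Subgroups of this kind were studied by Peterson and Thom \cite{PT}. We show that they carry all the higher homology.

\begin{thm}\label{structure}
Let $A\neq1$ be a finitely presented subgroup of a right-angled Artin group, and let $\mathcal K$ be a set of representatives for the conjugacy classes of its components.
\begin{enumerate}
\item[(a)] Components are malnormal, and every subgroup $L\ne1$ with $\bt_1(L)=0$ lies in exactly one of them.
\item[(b)] For every $\Z A$-module $M$ the map
$$\iota_k:\bigoplus_{K\in\mathcal K}H_k(K;M)\longrightarrow H_k(A;M)$$
is injective for $k=2$ and bijective for $k\ge3$. Moreover $\bt_k(A)=\sum_{K\in\mathcal K}\bt_k(K)$ for $k\geq 2$.
\item[(c)] At most $b_1(A)-1-\bt_1(A)$ members of $\mathcal K$ are non-abelian.
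\end{enumerate}
\end{thm}

The proof combines Kielak's work on Novikov rings \cite{Ki} with the almost stability theorem of Dicks and Dunwoody \cite{DD}. Earlier uses of \cite{Ki} to bound the dimension of kernels of maps to $\Z$ are in \cite{KL,Fi}. We then show that separability forbids components of two quasiconvex subgroups from overlapping without being nested. The idea of rescaling a cohomology class around a cycle in a graph of groups is taken from Sun, and goes back to Rubinstein and Wang \cite{RW}.

Theorem \ref{two} needs one more result, proved in Section 3.

\begin{thm}\label{fbc}
A hyperbolic group $F_n\rtimes\Z$, with $n\ge1$, is neither subgroup separable nor subgroup conjugacy separable.
\end{thm}

\section{Proofs}

Call a group $G$ \emph{weakly separable} if any two finitely generated subgroups $H\le H'$ with the same closure in the profinite topology of $G$ are isomorphic. Subgroup separable groups are weakly separable. So are subgroup conjugacy separable groups, since $H$ and $H'$ have the same image in every finite quotient. Weak separability passes to subgroups, and it is the only separability hypothesis we shall use.

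We need the following facts about quasiconvex subgroups $A,B$ of a torsion-free hyperbolic group $G$.
\begin{enumerate}
\item[(H1)] Put $C=A\cap B$. There is a finite subset of $G\setminus C$ such that any quasiconvex subgroups $C\le A'\le A$ and $C\le B'\le B$ which avoid it generate a quasiconvex subgroup $A'*_CB'$ \cite{MPS}.
\item[(H2)] If no positive power of $b$ lies in $A$, then for large $n$ the subgroup $\langle A,b^n\rangle$ is quasiconvex and equals $A*\langle b^n\rangle$ \cite{MP}.
\item[(H3)] If $\bigcap_{i=0}^n x^iAx^{-i}\ne1$ for all $n$, then a positive power of $x$ lies in $A$, since $A$ has finite height \cite{GMRS}.
\item[(H4)] If each element of a subgroup $K$ has a positive power in $A$, then $K\cap A$ has finite index in $K$. Indeed, for non-cyclic $K$ the limit set of $K$ lies in that of $A$, so an orbit of $K$ stays a bounded distance from $A$.
\end{enumerate}
If $G$ is also special, it embeds in a right-angled Artin group, and its quasiconvex subgroups are closed and are virtual retracts \cite{HW}.

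Let $X$ be a compact special cube complex and $G=\pi_1X$. A hyperplane $W$ of $X$ has a dual class $\alpha_W:G\to\Z$. Put $G_0=G$ and let $X_i$ be the cover corresponding to $G_i$. Let $N_i$ be the common kernel of the classes $\alpha_W:G_i\to\Z$, with $W$ a hyperplane of $X_i$. Let $G_{i+1}$ be their common kernel modulo $2$. All these subgroups are normal in $G$. The next lemma is a version of Agol's RFRS tower \cite{Ag0}.

\begin{lem}\label{tower}
Each $G/N_i$ is torsion-free, and $\bigcap_iG_i=1$.
\end{lem}

\begin{proof}
If $g\notin N_i$, then for some $j\le i$ we have $g\in G_j$ and $\alpha_W(g)\ne0$ for a hyperplane $W$ of $X_j$. On $G_i$ this class is a sum of hyperplane classes of $X_i$, so no positive power of $g$ lies in $N_i$.

Suppose that $1\ne g\in\bigcap G_i$, and let $\gamma$ be a combinatorial geodesic from a vertex $x$ to $gx$ in the universal cover. Choose $i$ so that edges of $\gamma$ dual to the same hyperplane of $X_i$ are also dual to the same hyperplane of $X_{i+1}$. The path $\gamma$ crosses each hyperplane of $X_i$ an even number of times. So it has a subpath $e\delta e'$ in which $e,e'$ are dual to one hyperplane $W$ of $X_i$, while $\delta$ misses $W$ and crosses each other hyperplane at most once.

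In $X_{i+1}$, close up $\delta$ by a path in the carrier of the hyperplane dual to $e$ and $e'$. This loop crosses each hyperplane of $X_i$ an even number of times. Hence $e$ and $e'$ cross $W$ in opposite directions, and every hyperplane crossed by $\delta$ crosses $W$. So $\gamma$ spells a non-reduced word in the right-angled Artin group of $X_i$. This is impossible, as the map from $X_i$ to the Salvetti complex is a local isometry.
\end{proof}

In particular, subgroups of right-angled Artin groups are RFRS. They are also residually torsion-free nilpotent. Let $A$ be such a group, and let $\D(A)\supset\Q A$ be its Linnell skew field, so that $\bt_k(A)=\dim H_k(A;\D(A))$. We recall its properties; see \cite{Ki,JZ}.

For $L\le A$ we have $\D(L)\subseteq\D(A)$, and $\D(A)=\D(L)\otimes_{\Q L}\Q A$ if the index is finite. Suppose that $\varphi:A\to\Q$ has kernel $N$ and image generated by $\varphi(t)>0$. Then $\D(A)$ is the Ore localization of the twisted Laurent ring $\D(N)[t^{\pm1}]$. Hence $\D(A)$ and the \emph{Novikov ring} $\Nov(A,\varphi)=\Q N((t))$ are both subrings of the skew field $\D(N)((t))$. We also use two deeper facts.
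\begin{enumerate}
\item[(D1)] The rank over $\D(A)$ of a matrix over $\Q A$ is at least the rank of its image under the augmentation $\Q A\to\Q$ \cite{JZ}.
\item[(D2)] Let $A$ be finitely generated, and let $P$ be a square matrix over $\Q A$ which is invertible over $\D(A)$. Then there are a finite index subgroup $A_1$ and $0\neq\varphi\in H^1(A_1;\Q)$ such that $P$, regarded as a matrix over $\Q A_1$, is invertible over $\Nov(A_1,\varphi)$ \cite[Theorem 5.2]{Ki}.
\end{enumerate}

Let $A$ be finitely presented. Call $0\ne\varphi\in H^1(A;\Q)$ \emph{generic} if some finite $2$-complex with fundamental group $A$ has the following property. Its second boundary matrix $J$ has a square submatrix $P$, of size $\operatorname{rank}_{\D(A)}J$, which is invertible over $\Nov(A,\varphi)$. After permuting columns we write $(P\ P')$ for the corresponding rows of $J$. They span the row space of $J$ over $\D(A)$.

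Genericity passes to finite index subgroups. It is an open condition, as one sees by truncating $P^{-1}$. By (D2), some finite index subgroup of $A$ has a generic class.

We can also treat two finitely presented subgroups $A,B$ of a special group $G$ at once. Apply (D2) in $G$ to the direct sum of their matrices, and restrict the support of the inverse to $A$ or to $B$. Given $1\ne c\in A\cap B$, Lemma \ref{tower} and openness let us make the class non-zero on a power of $c$. This gives a class on a finite index subgroup $G'$ which is generic on both $A\cap G'$ and $B\cap G'$.

\head{Proof of Theorem \ref{structure}.}
Call $L\le A$ \emph{null} if $H_1(L;\D(A))\to H_1(A;\D(A))$ is zero. Equivalently, every cocycle $A\to\D(A)$ is a coboundary on $L$. Choose cocycles $b_1,\dots,b_r$ spanning the right $\D(A)$-space of all cocycles, and put $b=(b_1,\dots,b_r)$. Then
$$g\cdot x=gx+b(g)$$
defines an action on $\D(A)^r$, and $L$ is null exactly when it fixes a point. Each $g\ne1$ has exactly one fixed point, namely $(1-g)^{-1}b(g)$. So $g$ lies in exactly one maximal null subgroup, and these subgroups are malnormal.

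Let $\X$ be the set of maximal null subgroups, with $A$ acting by conjugation. By Shapiro's lemma, a subgroup of a finite index subgroup $A_1$ is null in $A_1$ if and only if it is null in $A$. So $K\mapsto K\cap A_1$ identifies $\X$ with the corresponding set for $A_1$.

For a non-empty $A$-set $\Y$ put $\Delta\Y=\ker(\Z\Y\to\Z)$. There is an exact sequence
\begin{equation}\label{les}
\Tor_k(M,\Delta\Y)\to\bigoplus_{y\in A\backslash\Y}H_k(A_y;M)\xrightarrow{\ \iota_k\ }H_k(A;M)\to\Tor_{k-1}(M,\Delta\Y)\to\cdots .
\end{equation}

Take a generic class $\varphi$ on a finite index subgroup $A_1$, with kernel $N$, and write $\Nov=\Nov(A_1,\varphi)$. The cellular $1$-cocycles with values in $\D(A_1)$ are the solutions of $(P\ P')x=0$, and these have a basis with entries in $\Nov$. So we can choose the cocycle $b$ for $A_1$ with values in $\Nov^r$. Then $A_1$ acts on $\Y=\Nov^r$ by the formula above, and each non-trivial element fixes at most one point.

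\medskip\noindent\emph{Step 1: $\Delta\Y$ is flat over $\Z N$.}
It suffices to show that $\Delta\Y$ is projective over $\Z B$ for each finitely generated $B\le N$. We use induction on the rank of $B$. If $B$ fixes a point $y$, then $\Delta\Y\cong\Z[\Y\setminus\{y\}]$ is free. Suppose that $B$ fixes no point.

Let $V_n$ be the quotient of $\Y$ obtained by discarding all terms of degree at least $n$ in $t$. It is a free $\Q N$-module with an affine action of $N$, so a non-trivial element of $N$ fixes at most one of its points. Since $\Y=\varprojlim V_n$, for some $n$ the group $B$ fixes no point of $V_n$.

The cocycle defining this action becomes a coboundary in the coinduced module. Thus $V_n$ is an $N$-stable almost equality class of functions on $N$. By the almost stability theorem \cite[III.8.5]{DD}, it is the vertex set of an $N$-tree with finite, hence trivial, edge stabilizers. Therefore $\Delta V_n$ is free. By Grushko's theorem each vertex stabilizer $B_v$ has smaller rank than $B$.

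Let $\Y_v\subset\Y$ be the fibre over $v$. The group $B_v$ acts freely on $\Y\setminus\Y_v$, so $\Delta\Y_v$ is a $B_v$-summand of $\Delta\Y$. By induction it is projective over $\Z B_v$. The exact sequence
$$0\to\bigoplus_{v\in V_n}\Delta\Y_v\to\Delta\Y\to\Delta V_n\to0$$
now shows that $\Delta\Y$ is projective over $\Z B$.

\medskip\noindent\emph{Step 2: parts (a) and (b).}
As $A_1/N\cong\Z$, the module $\Delta\Y$ has flat dimension at most $1$ over $\Z A_1$. Moreover
$$\Tor_1^{A_1}(\D(N)[t^{\pm1}],\Delta\Y)=\Tor_1^N(\D(N),\Delta\Y)=0.$$
Ore localization is flat, so $\Tor_1^{A_1}(\D(A_1),\Delta\Y)=0$.

Consider (\ref{les}) for the $A_1$-set $\Y$ with $M=\D(A_1)$. The map $\iota_1$ is injective. It is also zero, since the non-trivial stabilizers are maximal null subgroups. So these stabilizers have $\bt_1=0$.

If $K\in\X$ and $\varphi$ is non-zero on $K\cap A_1$, then $K\cap A_1$ is one of these stabilizers, because $1-g$ is a unit of $\Nov$ when $\varphi(g)\ne0$. For any given $K$ we can choose such a $\varphi$. Hence every $K\in\X$ has $\bt_1(K)=0$. Conversely, every subgroup with $\bt_1=0$ is null. So $\X$ is the set of components, and (a) follows.

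Fix $\varphi$ again. If $K\cap A_1$ is not a stabilizer of a point of $\Y$, then it lies in $N$ and acts freely on $\Y$. By Step 1 it has homological dimension at most $1$. Replacing $\Y$ by $\X$ therefore does not change the direct sum in (\ref{les}) for $k\ge2$, nor for $k=1$ and $M=\D(A_1)$. Thus $\Delta\X$ has flat dimension at most $1$ over $\Z A_1$, and $\Tor_1^{A_1}(\D(A_1),\Delta\X)=0$.

Both statements pass to $A$. For the second, use Shapiro's lemma. For the first, the flat dimension $n$ over $\Z A$ is finite because $A$ has finite cohomological dimension. The functor $\Tor_n^A(-,\Delta\X)$ is left exact, and every module embeds in one induced from $A_1$, so $n\le1$. Now (\ref{les}) gives (b), and shows that $\iota_2$ is bijective for $M=\D(A)$.

\medskip\noindent\emph{Step 3: part (c).}
Write $\D=\D(A)$, and let $I_L$ be the augmentation ideal of $\Q L$. Choose an epimorphism $(\Q A)^n\to I_A$. Put
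$$E=(\Q A)^n\oplus\bigoplus_{K\in\mathcal K}\Q A\otimes_{\Q K}I_K,\qquad R=\ker(E\to I_A).$$
For $k\ge1$ the map $\Tor_k(M,E)\to\Tor_k(M,I_A)$ is $\iota_{k+1}$. By Step 2, $R$ is flat and $\D\otimes R\to\D\otimes E$ is injective.

Take $m$ non-abelian members of $\mathcal K$. Let $E_0$ be the sum of $(\Q A)^n$ and their $m$ summands. Each of these groups has a non-abelian torsion-free nilpotent quotient, so its first Betti number is at least $2$. Hence $R\cap E_0$ contains at least $n+2m-b_1(A)$ elements which are linearly independent in $\Q\otimes_AE_0$, and so in $\Q\otimes_AR$.

By Lazard's theorem $R$ is a direct limit of finitely generated free modules. So (D1) shows that these elements are independent in $\D\otimes R$, and hence in $\D\otimes E_0$. They lie in the kernel of the surjection $\D\otimes E_0\to\D\otimes I_A$. These two spaces have dimensions $n+m$ and $1+\bt_1(A)$. Therefore
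$$n+2m-b_1(A)\le n+m-1-\bt_1(A),$$
which is (c). \qed

\medskip
Components need not be known to be finitely generated. The following lemma is a substitute for their fibring.

\begin{lem}\label{link}
Let $A$ be as in Theorem \ref{structure} and let $\varphi$ be generic on $A$. Let $c,c'$ lie in the same component, with $\varphi(c)=\varphi(c')>0$. Then one finitely generated subgroup of $\ker\varphi$ contains $c^{-i}c'^{\,i}$ for all $i\ge0$.
\end{lem}

\begin{proof}
Work in the universal cover of the $2$-complex in the definition of genericity. Give the cells heights so that $g$ raises height by $\varphi(g)$. Fix a vertex $o$, and let $[g]$ be an edge path from $o$ to $go$. The chain
$$y=\sum_{k\ge0}\bigl(c^k[c]-c'^{\,k}[c']\bigr)=(1-c)^{-1}[c]-(1-c')^{-1}[c']$$
has coefficients in both $\Nov(A,\varphi)$ and $\D(A)$. As $\langle c,c'\rangle$ is null, every $\D(A)$-valued cocycle vanishes on $y$. So $y$ is a linear combination of the rows $(P\ P')$. Its coefficients are obtained from entries of $y$ by multiplying by $P^{-1}$, so they lie in the Novikov ring. Thus $y=\partial w$, where $w$ is a $2$-chain with only finitely many cells below each height.

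Let $y_i$ be the part of $y$ with $k<i$, and let $w_i$ be the part of $w$ below height $i\varphi(c)$. Then
$$y_i-\partial w_i=\partial(w-w_i)-(y-y_i).$$
Comparing the two sides, this finite chain is supported within a distance $D$ of height $i\varphi(c)$, where $D$ does not depend on $i$. Its boundary is $c^io-c'^{\,i}o$.

Translating by $c^{-i}$, we see that $o$ and $c^{-i}c'^{\,i}o$ are joined in the graph formed by the edges with heights in $[-D,D]$. The group $\ker\varphi$ acts freely and cocompactly on this graph. So the stabilizer of the connected piece containing $o$ is finitely generated, and it contains all the $c^{-i}c'^{\,i}$.
\end{proof}

The next proposition is where separability enters.

\begin{pro}\label{nested}
Let $G$ be a weakly separable hyperbolic special group. Let $K$ and $L$ be components of quasiconvex subgroups $A$ and $B$ respectively. If $K\cap L\ne1$, then $K\cap L$ has finite index in $K$ or in $L$.
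\end{pro}

\begin{proof}
If $K\cap B$ has finite index in $K$, then $\bt_1(K\cap B)=0$, so $K\cap B\le L$ and we are done. The same holds with the roles exchanged. By (H4) we may therefore suppose that some $a\in K$ and $b\in L$ have no positive power in $C=A\cap B$. Let $1\ne c\in K\cap L$. We shall contradict weak separability.

\medskip\noindent\emph{Step 1: a graph of groups.}
We may replace $A,B$ by finite index subgroups and $a,b,c$ by powers. So assume that $\varphi$ is an integral class on a finite index subgroup of $G$ containing $A$ and $B$, that it is generic on both, and that $\varphi(c)>0$.

Since $C$ is closed, (H1) lets us assume that $\Pi=\langle A,B\rangle$ is quasiconvex and equal to $A*_CB$. Shrinking $A$ once more, we may assume that $\Pi$ has infinite index in $G$. By (H2) we may also assume that
$$C*aCa^{-1}\le A\qquad\text{and}\qquad C*bCb^{-1}*b^2Cb^{-2}\le B$$
are quasiconvex free products. They are then virtual retracts.

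Choose a finite index normal subgroup $\Pi_0$ of $\Pi$ such that these retractions are defined on $A_0=A\cap\Pi_0$ and $B_0=B\cap\Pi_0$. Put $C_0=C\cap\Pi_0$. Compose each retraction with the projection to the last free factor and then with $\varphi$. We obtain $\psi:A_0\to\Z$ and $u:B_0\to\Z$ such that
$$\psi=0\text{ on }C_0,\qquad \psi=\varphi\text{ on }aC_0a^{-1},$$
$$u=0\text{ on }C_0\text{ and }bC_0b^{-1},\qquad u=\varphi\text{ on }b^2C_0b^{-2}.$$
The retractions also show that the cosets $C,aC$ lie in different $A_0$-orbits, and that $C,bC$ lie in different $B_0$-orbits.

Replace $c$ by a power in $C_0$. Choose a prime $q\nmid\varphi(c)$ so large that $\varphi_A=\varphi+\psi/q$ is generic on $A_0$. Put
$$A^*=\ker\varphi_A,\quad B^*=B_0\cap\ker\varphi,\quad C^*=C_0\cap\ker\varphi,\quad s=ab^{-1}.$$
Then $A^*\cap C=B^*\cap C=C^*$. Moreover $s$ conjugates $B^*\cap bCb^{-1}=bC^*b^{-1}$ to $A^*\cap aCa^{-1}=aC^*a^{-1}$. By normal forms in $\Pi$, the group $H^*=\langle A^*,B^*,s\rangle$ is the fundamental group of a graph of groups with two vertices and two edges joining them. The vertex groups are $A^*$ and $B^*$, and the edge groups are $C^*$ and $bC^*b^{-1}$. Let $v$ be the vertex of its Bass--Serre tree with stabilizer $B^*$. Note that $u$ vanishes on the stabilizers of all edges at $v$.

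\medskip\noindent\emph{Step 2: a subgroup with a large closure.}
Put $c_1=aca^{-1}\in K$, and $c_2=bcb^{-1}$, $c_3=b^2cb^{-2}\in L$. Since $\varphi_A(c^{q+1})=\varphi_A(c_1^q)$, Lemma \ref{link} gives finitely generated subgroups $A^\flat\le A^*$ and $B^\flat\le B^*$ such that
$$c^{-(q+1)i}c_1^{qi}\in A^\flat,\qquad c^{-i}c_2^{\,i},\ c^{-i}c_3^{\,i}\in B^\flat\qquad(i\ge0).$$
Let $H=\langle A^\flat,B^\flat,s\rangle$. Recall that $sc_2s^{-1}=c_1$. In any finite quotient of $G$, and for each $i\ge0$, the elements
$$c^{(q+1)i},\quad c_1^{qi},\quad c_2^{qi},\quad c^{qi}$$
are therefore either all in the image of $H$ or all outside it.

Let $d$ be the least positive integer with $c^d$ in that image. If $q$ divided $d$, then taking $i=d/q$ would give $q\mid q+1$. So $d$ is prime to $q$. Let $\eta\in\widehat\Z$ have coordinate $1$ in $\Z_q$ and all other coordinates $0$. It follows that $\gamma=c^\eta$ lies in the closure $\overline H$ of $H$ in $\widehat G$.

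\medskip\noindent\emph{Step 3: a finite index subgroup of $H$ is not closed in $H$.}
Finite index subgroups of $B$ are closed in $G$. So $G$ has a finite index normal subgroup $U$ with $\varphi(U\cap B)\subseteq q\Z$. Then $\gamma\notin\overline UB^*$, because $q\nmid\varphi(c^j)$ when $j\equiv1\pmod q$. Write $\gamma=\gamma_0h$ with $\gamma_0\in\overline{H\cap U}$ and $h\in H$. Then $h\notin UB^*$, so $hv$ and $v$ lie in different orbits of $H^*\cap U$.

Since $u$ vanishes on edge groups, there is a homomorphism $u_0:H^*\cap U\to\Z$ which equals $u$ on $B^*\cap U$ and is zero on the stabilizers of vertices outside the orbit of $v$. Let $z\in U$ be a positive power of $c^{-1}c_3$. Then $u_0(z)\ne0$. For $i\ge0$ we have
$$c^{-i}(c^{-1}c_3)c^i=(c^{-i-1}c_3^{\,i+1})(c^{-i}c_3^{\,i})^{-1}\in B^\flat.$$
Hence $\gamma^{-1}z\gamma\in\overline{B^\flat\cap U}$. Consequently $\gamma_0^{-1}z\gamma_0$ lies in the closure of $h(B^\flat\cap U)h^{-1}$, a subgroup on which $u_0$ vanishes.

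Take $m>|u_0(z)|$ and let $H_1$ be the kernel of $u_0$ modulo $m$ on $H\cap U$. Suppose that $H_1$ is closed in $H$ for the topology induced from $G$. Then $u_0$ modulo $m$ extends continuously to $\overline{H\cap U}$. The extension has the same value on $z$ and on $\gamma_0^{-1}z\gamma_0$, but the first value is non-zero and the second is zero. So $H_2=H\cap\overline{H_1}$ is strictly larger than $H_1$.

\medskip\noindent\emph{Step 4: the contradiction.}
By (H4) and (H2) there is $y\ne1$ with $\langle\Pi,y\rangle=\Pi*\langle y\rangle$. Consider the preimages of $H_1$ and $H_2$ under the retraction $H*\langle y\rangle\to H$. They are finitely generated and have the same closure. They have different finite indices in a group with $0<\bt_1<\infty$, so they are not isomorphic.
\end{proof}

\begin{cor}\label{power}
Let $G$ be as in Proposition \ref{nested}, and let $K$ be a component of a quasiconvex subgroup $S$. If $K\cap xKx^{-1}\ne1$, then a positive power of $x$ lies in $S$.
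\end{cor}

\begin{proof}
Replacing $x$ by $x^{-1}$ if necessary, we may assume that $K\cap xKx^{-1}$ has finite index in $K$. Then so does $\bigcap_{i=0}^nx^iKx^{-i}$ for every $n$, and (H3) applies.
\end{proof}

\head{Proof of Theorem \ref{main}.}
We prove the theorem for weakly separable $G$. We may pass to finite index subgroups, so let $G=\pi_1X$ with $X$ compact special.

\medskip\noindent\emph{1. The dimension.}
Passing to a further finite index subgroup, we may assume that $G$ has a malnormal quasiconvex hierarchy ending in trivial groups \cite{AGM}. We show by induction that each group $\Gamma$ in it has homological dimension at most $3$. This suffices, as $G$ has a finite classifying space.

The group $\Gamma$ acts on a tree with one orbit of edges and with malnormal edge stabilizers. The edge and vertex stabilizers are quasiconvex and, by induction, have dimension at most $3$. By the Mayer--Vietoris sequence, it is enough to prove that for every module $M$ the map
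\begin{equation}\label{mv}
H_3(\Gamma_e;M)\longrightarrow\bigoplus_vH_3(\Gamma_v;M)
\end{equation}
is injective, where $v$ runs over representatives of the vertex orbits.

Form a graph $\mathcal G$ as follows. Its vertices are the pairs $(v,K)$ with $K$ a component of $\Gamma_v$, and its edges are the pairs $(e,K)$ with $K$ a component of $\Gamma_e$. If $e$ joins $v$ to $w$, then $(e,K)$ joins $(v,K_v)$ to $(w,K_w)$, where $K_v$ and $K_w$ are the components containing $K$. By Theorem \ref{structure}(b), the map (\ref{mv}) is obtained by applying $\Tor_3^\Gamma(M,-)$ to the boundary map $C_1(\mathcal G)\to C_0(\mathcal G)$.

By Proposition \ref{nested}, one of $K_v,K_w$, say $K_v$, has a finite index subgroup in $\Gamma_v\cap\Gamma_w=\Gamma_e$. Malnormality gives $K_v\le\Gamma_e$, and so $K_v=K$. Malnormality also shows that $(e,K)$ is the only edge at $(v,K_v)$. Thus every edge of $\mathcal G$ has an end of valence one. Choose such ends equivariantly. Projection onto them splits the boundary map, so (\ref{mv}) is injective.

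\medskip\noindent\emph{2. The $\ell^2$-Betti numbers.}
Suppose that $\bt_k(G)>0$ for some $k\ge2$. We use the notation of Lemma \ref{tower}. L\"uck's approximation theorem holds for sequences of finite index normal subgroups converging to $1$, nested or not \cite{Lu,ES}. So we can fix $i$ such that every finite index normal subgroup $G'$ of $G$ contained in $G_i$ satisfies
\begin{equation}\label{luck}
b_1(G')-\bt_1(G')\le\tfrac12[G:G'].
\end{equation}

For $m\ge2$ let $G^m$ be the common kernel modulo $m$ of the hyperplane classes of $X_i$. It is normal in $G$ and contains $N_i$. Let $X^m\to X$ be the corresponding cover, and let $d_m$ be its degree.

If a hyperplane $W$ of $X_i$ separates, then $\alpha_W=0$. Otherwise $\alpha_W$ is onto, and the hyperplanes of $X^m$ over $W$ fall into $m$ families permuted cyclically by $G_i$. Choose one family for each non-separating $W$, and let $Y^m$ be the union of the cubes which miss the chosen hyperplanes. The connected pieces of $Y^m$ are locally convex, so their fundamental groups are quasiconvex. These groups lie in $N_i$.

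Only $O(d_m/m)$ cubes have been removed. So the ordinary and $\ell^2$-Betti numbers of $Y^m$ differ from those of $X^m$ by $O(d_m/m)$. Let $\nu_m$ be the number of conjugacy classes of non-cyclic components of these fundamental groups, summed over the pieces of $Y^m$. Non-cyclic subgroups of $G$ are non-abelian, so Theorem \ref{structure}(c) and (\ref{luck}) give
\begin{equation}\label{upper}
\nu_m\le b_1(Y^m)-\bt_1(Y^m)\le\bigl(\tfrac12+O(1/m)\bigr)d_m .
\end{equation}

For some $m_0$ we have $\bt_k(Y^{m_0})>0$. By Theorem \ref{structure}(b), some piece $Z$ of $Y^{m_0}$ has a fundamental group with a non-cyclic component $K_0$. Fix $Z$ and $K_0$, and let $m$ grow. Since $\pi_1Z\le N_i$, the map $Z\to X$ has $d_m$ lifts to $X^m$, one for each coset $G^mg$. A given edge of $Z$ crosses a chosen hyperplane in at most $d_m/m$ of these lifts. So all but $O(d_m/m)$ of the lifts lie in $Y^m$. For each such lift, $gK_0g^{-1}$ lies in a component of the fundamental group of a piece of $Y^m$.

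Suppose that two cosets give the same piece and conjugate components. Then we can choose representatives $g,g'$ with $gK_0g^{-1}$ and $g'K_0g'^{-1}$ in a single component $K$ of the group $S\le N_i$ of that piece. For $x=g'g^{-1}$ we have $K\cap xKx^{-1}\ne1$. By Corollary \ref{power}, a positive power of $x$ lies in $N_i$. As $G/N_i$ is torsion-free, $x\in N_i\le G^m$, and the two cosets are equal.

Hence $\nu_m\ge(1-O(1/m))d_m$. This contradicts (\ref{upper}) for large $m$. \qed

\head{Proof of Corollary \ref{examples}.}
All these groups are hyperbolic and virtually special \cite{Ag,HW2,Wi,OW}. In (i) and (ii) the dimension is at least $4$. In (iii) and (iv) the group is infinite, has rational dimension $2$ and has positive Euler characteristic, so $\bt_2>0$. \qed

\section{Free-by-cyclic groups}

We prove here that a hyperbolic group $F_n\rtimes\Z$ is not weakly separable. The aim is to find a finite index subgroup which is a strictly ascending HNN extension, as in the examples of \cite{LNW}. The use of closed orbits to bound a cone of the Bieri--Neumann--Strebel invariant follows Dowdall, Kapovich and Leininger \cite{DKL}.

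\begin{lem}\label{ascending}
Let $B$ be a finitely generated free subgroup of a weakly separable hyperbolic group. If $t^{-1}Bt\le B$, then $t^{-1}Bt=B$.
\end{lem}

\begin{proof}
The subgroups $B$ and $B'=t^{-1}Bt$ have the same image in every finite quotient. Suppose that $B'\ne B$. Then $B$ is non-cyclic, by hyperbolicity. As the two groups have the same rank, $B'$ has infinite index in $B$. By Hall's theorem some $1\neq g\in B$ satisfies $\langle B',g\rangle=B'*\langle g\rangle$. This group has the same closure as $B'$ and larger rank, a contradiction.
\end{proof}

A \emph{labelled graph} is a finite directed graph whose arrows carry elements of a group $G$. The label of a directed path is the product of the labels of its arrows. Cycles are directed and need not be simple.

\begin{lem}\label{sparse}
Let $G$ be a hyperbolic group acting freely and cocompactly on a CAT(0) cube complex, and let $\varphi:G\to\Z$ be a homomorphism. Let $\T$ be a labelled graph with $\varphi=1$ on every arrow. Suppose that $\varphi(g)>0$ and that no power of $g$ is conjugate to the label of a cycle of $\T$.

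Then there are a finite index subgroup $G_1$ and a homomorphism $\beta:G_1\to\Z$ such that $\beta=\varphi$ on $\langle g\rangle\cap G_1$, and $|\beta(h)|<\varphi(h)$ whenever $h\in G_1$ is conjugate in $G$ to the label of a cycle.
\end{lem}

\begin{proof}
Fix a vertex $o$ of the cube complex. A directed path in $\T$ with labels $g_1,g_2,\dots$ and an element $x\in G$ give points $xo,\ xg_1o,\ xg_1g_2o,\dots$. Join consecutive points by translates of fixed edge paths, and call the result a \emph{$\T$-path}. Since $\varphi$ increases by $1$ at each step, $\T$-paths are uniform quasigeodesics.

Let $G_0$ be a finite index subgroup with special quotient \cite{Ag}. Replace $g$ by a power in $G_0$, and let $\gamma$ be a combinatorial axis of $g$. For each $R$, a $\T$-path can stay $R$-close to a translate of $\gamma$ for only a bounded time. Otherwise the pigeonhole principle would give a cycle whose label is conjugate to a power of $g$.

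Let $W$ be a hyperplane crossed by $\gamma$, and let $S$ be its stabilizer in $G_0$. As $\gamma$ crosses $W$ only once, no positive power of $g$ lies in $S$. By (H2), $L=S*\langle g^m\rangle$ is quasiconvex for large $m$.

Write $l\in L\setminus S$ in normal form. This joins any point of $W$ to any point of $lW$ by a path made alternately of geodesics in translates of $W$ and segments of length at least $m$ in translates of $\gamma$. These segments have bounded overlap with the adjacent geodesics and with each other. So for large $m$ the path is a quasigeodesic with constants independent of $m$. By stability of quasigeodesics we can fix $m$ such that:
\begin{enumerate}
\item[(i)] no $\T$-path meets two distinct $L$-translates of $W$;
\item[(ii)] the only $L$-translates of $W$ which meet $\gamma$ are the $g^{mk}W$.
\end{enumerate}

Now take $R$ large. The elements $x$ with $d(W,xW)\le R$ form finitely many double cosets $SxS$. Since $L$ is closed, there is a finite index subgroup $G_1$ with $L\le G_1\le G_0$ such that every such $x$ in $G_1$ lies in $L$. Let $\alpha:G_1\to\Z$ be dual to the image of $W$.

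For large $R$, (ii) gives $\alpha(g^m)=\pm1$. By (i), a $\T$-path meets distinct $G_1$-translates of $W$ only at points more than $R$ apart. Suppose that $h\in G_1$ is conjugate to the label of a cycle. Then $h$ translates a $\T$-path along itself by a length at most $\kappa\varphi(h)$, where $\kappa$ depends only on the fixed edge paths. Hence $|\alpha(h)|\le\kappa\varphi(h)/R$. Take $R>\kappa\varphi(g^m)$ and $\beta=\alpha(g^m)\varphi(g^m)\alpha$.
\end{proof}

Let $\theta$ be a fully irreducible atoroidal automorphism of a finitely generated free group $F$. Let $G=F\rtimes_\theta\Z$, with projection $\varphi:G\to\Z$. This group is hyperbolic \cite{Br} and acts freely and cocompactly on a CAT(0) cube complex \cite{HaW}. Choose train track maps $f_\pm:\Gamma_\pm\to\Gamma_\pm$ representing $\theta^{\pm1}$ \cite{BH}.

The universal cover of the mapping torus of $f_+$ contains a copy of the tree $\widetilde\Gamma_+$ at each integer level. A lift of $f_+$ maps each copy to the next, and we call this map the \emph{flow}. Choose a lift $\tilde e$ at level $0$ of each edge $e$.

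Let $\E_+$ be the labelled graph with a vertex for each edge $e$, and with an arrow $e\to e'$ labelled $g$ whenever $g\tilde e'$ lies in the image of $\tilde e$. Define $\V_+$ in the same way using the vertices of $\Gamma_+$. We choose signs so that $\varphi=1$ on all these labels. The map $f_-$ similarly gives graphs $\E_-$ and $\V_-$, with $\varphi=-1$ on their labels. Let $\T$ be the disjoint union of $\V_+$ with the graphs obtained from $\E_-$ and $\V_-$ by reversing arrows and inverting labels.

Let $T$ be the forward limit tree of $f_+$, with metric completion $\overline T$. We recall some standard facts from \cite{BFH,LL,CHL}. The group $G$ acts on $T$ by homotheties, and each $g$ with $\varphi(g)\ne0$ has a unique fixed point $p(g)\in\overline T$. There is a map $\pi:\widetilde\Gamma_+\to T$, injective on edges, which semiconjugates lifts of powers of $f_+$ to the corresponding homotheties. There is also a $G$-equivariant map $\mathcal Q:\partial F\to\overline T\cup\partial T$. Let $\Omega\subset\overline T$ be the set of points with at least two preimages under $\mathcal Q$. The two ends of a leaf of the attracting lamination $\Lambda$ of $f_-$ have the same image under $\mathcal Q$. This image lies in $\Omega$ and depends continuously on the leaf.

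Coulbois and Hilion \cite{CH} show that $\Omega$ is totally disconnected unless the limit tree of $\theta^{-1}$ is geometric. Both limit trees are geometric only if $\theta$ comes from a surface homeomorphism \cite{Gu,HM}, and this is excluded because $\theta$ is atoroidal. Replacing $\theta$ by $\theta^{-1}$ if necessary, we assume that $\Omega$ is totally disconnected.

\begin{lem}\label{orbit}
Some cycle of $\E_+$ has a label no power of which is conjugate to the label of a cycle of $\T$.
\end{lem}

\begin{proof}
Suppose not, and fix an edge $e$ of $\Gamma_+$. A cycle of $\E_+$ at $e$ with label $g$ gives a lift of a power of $f_+$ with a fixed point in $\tilde e$, and $\pi$ sends this point to $p(g)$. As $f_+$ is irreducible and expanding, these points $p(g)$ are dense in the arc $\pi(\tilde e)$.

Repeating the cycle gives a line through $1$ in the Cayley graph of $G$. By assumption, a line coming from a cycle of $\T$ has the same endpoints. The two lines are uniform quasigeodesics, so the second meets $F$ in a fixed finite set $\Phi$. Thus a power of $g$ equals $xhx^{-1}$, where $x\in\Phi$ and $h$ is the label of a cycle of $\T$. In particular $p(g)=xp(h)$.

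The graphs $\V_\pm$ account for only finitely many points $p(h)$. Otherwise $h^{-1}$ labels a cycle of $\E_-$ at some edge $e'$. The corresponding lift of a power of $f_-$ maps $\tilde e'$ over itself. Its iterates on $\tilde e'$ produce a ray whose endpoint $\xi\in\partial F$ is fixed by $h^2$. This ray lies in a leaf of $\Lambda$ through $\tilde e'$. So $\mathcal Q(\xi)$ lies in $\overline T$ and is fixed by $h^2$, whence $\mathcal Q(\xi)=p(h)$.

The leaves through the finitely many edges $x\tilde e'$ form a compact set. Hence all but finitely many of the points $p(g)$ lie in one compact subset of $\Omega$. That subset contains the arc $\pi(\tilde e)$, a contradiction.
\end{proof}

\head{Proof of Theorem \ref{fbc}.}
Suppose that the group is weakly separable. Its monodromy is atoroidal. Take a non-trivial free factor of least rank whose conjugacy class is periodic. Its mapping torus is a subgroup with fully irreducible atoroidal monodromy, so we may assume that we are in the situation above.

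Take $g$ from Lemma \ref{orbit}, and then $G_1$ and $\beta$ from Lemma \ref{sparse}. Lift the four labelled graphs to the finite covers corresponding to $G_1$. For $0\le s\le1$, the class $\varphi-s\beta$ is positive on the cycles over $\V_+$ and negative on those over $\E_-$ and $\V_-$. For $s=1$ it vanishes on a cycle over $\E_+$. There are only finitely many simple cycles. So for some rational $s\in(0,1]$, the class $\chi=\varphi-s\beta$ is non-negative on all cycles over $\E_+$ and zero on at least one.

Let $X_\pm$ and $P_\pm$ be the operators induced by the two flows on horizontal $1$-chains and on $0$-chains. The vertices and vertical edges of each mapping torus form a subcomplex with boundary map $1-P_\pm$. The quotient complex has boundary map $1-X_\pm$. Over $\Nov(G_1,-\chi)$ the series $\sum X_-^k$ and $\sum P_-^k$ converge, so
$$H_1(G_1;\Nov(G_1,-\chi))=0.$$
By Sikorav's theorem (see \cite{Ki}) and \cite{BNS}, $G_1$ is an ascending HNN extension of a finitely generated subgroup $B\le\ker\chi$.

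We check that $B$ is free. It is finitely presented by \cite{FH} and has cohomological dimension at most $2$. So $V=H^2(B;\Z G_1)$ is a finitely generated $\Z G_1$-module, and it is graded by $\chi$. The stable letter induces a module endomorphism $\tau$ of $V$ which shifts degrees. It is onto, since restriction to a subgroup is onto in the top dimension. As $H^3(G_1;\Z G_1)=0$, the map $1-\tau$ is also onto. By the grading $\tau$ is locally nilpotent, and so it is nilpotent. Hence $V=0$ and $B$ is free.

By Lemma \ref{ascending}, $B=\ker\chi$. Sikorav's theorem now gives $H_1(G_1;\Nov(G_1,\chi))=0$. The operator $1-P_+$ is invertible over this ring, so $1-X_+$ is onto.

Since $\chi$ is non-negative on the cycles over $\E_+$, we can assign heights to the horizontal edges with two properties. Each $x\in G_1$ raises height by $\chi(x)$, and the flow never lowers height. Let $X_0$ be the height-preserving part of $X_+$. Choose an edge $\tilde e$ lying over a cycle on which $\chi$ vanishes, and write $\tilde e=(1-X_+)y$.

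Let $y_0$ be the part of $y$ of least height; it is a finite chain. The operator $X_0$ raises the level by one, so $(1-X_0)y_0\ne0$. Therefore $(1-X_0)y_0=\tilde e$. Comparing levels gives $y_0=\sum_{k\ge0}X_0^k\tilde e$, so $X_0^k\tilde e=0$ for large $k$.

On the other hand, $f_+$ is a train track map, so the image of $\tilde e$ under each iterate of the flow is an embedded path. No terms of $X_0^k\tilde e$ can therefore cancel. The chosen cycle contributes a term for every $k$, which is a contradiction. \qed

\head{Proof of Theorem \ref{two}.}
Suppose that $G$ is weakly separable. The proof of Theorem \ref{main} gives $\bt_2(G)=0$. Kielak and Linton \cite{KL} show that a hyperbolic virtually special group of rational dimension at most $2$ with $\bt_2=0$ is virtually free-by-cyclic. Here the free kernel need not be finitely generated.

By Linton \cite{Li}, a hyperbolic free-by-cyclic group is locally quasiconvex unless it contains the mapping torus of an injective endomorphism of a non-trivial finitely generated free group. By Lemma \ref{ascending}, such an endomorphism would be an automorphism. It would be atoroidal, so its mapping torus would be hyperbolic \cite{Br}. That mapping torus would also be weakly separable, contrary to the proof of Theorem \ref{fbc}. Hence $G$ is locally quasiconvex.

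Conversely, if $G$ is locally quasiconvex then it is subgroup separable \cite{HW}. If it is also torsion-free, it is subgroup conjugacy separable by \cite[Theorem 1.2]{CZ2}; see also \cite{CZ1,BB}. \qed

\end{document}
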